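\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newcommand{\setC}{\mathbb{C}}
\newcommand{\setH}{\mathbb{H}}
\newcommand{\setN}{\mathbb{N}}
\newcommand{\setR}{\mathbb{R}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem*{ques}{Question}

\begin{document}

\title{Poincar\'e--Einstein fillings of thin connected sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a long, almost round neck in the conformal infinity of a Poincar\'e--Einstein manifold is always filled by an almost hyperbolic one-handle. Nothing is assumed about the topology of the filling, or about the boundary outside the neck.

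If one side of the neck has positive Yamabe constant, the handle separates and the filling is a boundary connected sum. This is a converse to the gluing construction of Mazzeo and Pacard.

It follows that every four-manifold with a $\setC P^2$ summand, in particular the nontrivial $S^2$-bundle over $S^2$, carries an open set of conformal classes that have no Poincar\'e--Einstein filling.
\end{abstract}

\maketitle

We study the Dirichlet problem at infinity for Einstein metrics, when the topology of the solution is not prescribed. Let $\bar X$ be a compact connected manifold of dimension $n+1\geq4$, with interior $X$ and boundary $M=\{x=0\}$. A metric $g$ on $X$ is \emph{Poincar\'e--Einstein} if $\Ric_g=-ng$ and $x^2g$ extends to a $C^2$ metric on $\bar X$. The conformal class induced on $M$ is the conformal infinity of $g$. We always suppose it smooth, and we call $(X,g)$ a \emph{filling} of this class.

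Conformal classes near the round sphere have fillings, by Graham and Lee \cite{GL}, and this perturbation result extends to all nondegenerate fillings \cite{Biq,Lee}. Mazzeo and Pacard \cite{MP} showed that two nondegenerate fillings can be joined by a one-handle carrying an almost hyperbolic metric. The result is a filling of the connected sum of the two boundaries, taken with a thin neck.

Our purpose is to decide whether all fillings of a thin connected sum have this shape. The difficulty is that no information on the interior is available in advance. The earlier results closest to ours control all fillings under a hypothesis on the whole boundary. The round sphere bounds only hyperbolic space, and a Yamabe constant close to that of the sphere forces the curvature to be close to $-1$, by Dutta--Javaheri and Li--Qing--Shi \cite{DJ,LQS}. The product $S^1\times S^{n-1}$ with a long circle has only hyperbolic fillings, by Chang--Yang--Zhang \cite{CYZ}. Here the hypothesis will concern the neck alone, and the Yamabe constant of the boundary may be arbitrarily negative.

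To state the results, write hyperbolic space $\setH=\setH^{n+1}$ in coordinates around a geodesic,
\begin{equation}\label{eq:model}
 g_\setH=d\rho^2+\cosh^2\!\rho\,dt^2+\sinh^2\!\rho\;g_{S^{n-1}} .
\end{equation}
Its sphere at infinity, with two points removed, is the cylinder $\setR\times S^{n-1}$ with metric $\gamma_0=dt^2+g_{S^{n-1}}$. Let $C_L=[-L,L]\times S^{n-1}$. The slab $H_T=\{|t|\leq T\}\subset\setH$, together with its boundary at infinity $C_T$, forms a one-handle $\bar H_T\simeq[-T,T]\times D^n$. An \emph{$(L,\delta)$-neck} in a conformal manifold $M$ is an embedding $C_L\subset M$, together with a metric $\gamma$ in the conformal class such that $\|\gamma-\gamma_0\|_{C^2(C_L)}\leq\delta$.

\begin{theo}\label{th:handle}
Given $n\geq3$, $k\in\setN$ and $T,\epsilon>0$, there exist $L>T$ and $\delta>0$ with the following property. If the conformal infinity of a Poincar\'e--Einstein manifold $(X^{n+1},g)$ has an $(L,\delta)$-neck, then there is an embedding $\Psi:\bar H_T\to\bar X$ such that
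\begin{itemize}
\item $\Psi^{-1}(M)=C_T$, and $\Psi$ is the identity on $C_T$;
\item $|\nabla^i(\Psi^*g-g_\setH)|\leq\epsilon$ on $H_T$, for $0\leq i\leq k$.
\end{itemize}
\end{theo}

In particular, the middle sphere $S=\{0\}\times S^{n-1}$ of the neck bounds a properly embedded ball in every filling. Some length is needed: for a short circle, $S^1\times S^{n-1}$ is filled by the AdS--Schwarzschild metrics on $\setR^2\times S^{n-1}$ \cite{HP}, where $S$ is not null-homotopic.

The proof attaches to each point $p\in X$ a measure $\mu_p$ on $M$, the volume form of the boundary as seen from $p$. Its mass is at most $1$, and its density is a subsolution of the Yamabe equation. These two facts come from \cite{DJ,LQS}, where they are compared with the Yamabe constant of $M$. We localize them in the neck and obtain an alternative, of the kind familiar in concentration--compactness \cite{Lio}: either $\mu_p$ has almost no mass in the middle of the neck, or it is close to the visual measure of a point of $\setH$. Sending $p$ to this point gives the inverse of $\Psi$. The use of measures at infinity to define a map to $\setH$ is in the spirit of the barycentre method \cite{BCG}.

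\medskip
Suppose now that $M$ is connected and that $S$ cuts it into two pieces $M_-$ and $M_+$, on the sides $t\leq0$ and $t\geq0$. Let $\hat M_\pm$ be the closed manifolds obtained by capping $S$ with a ball, so that $M=\hat M_-\#\hat M_+$. Set $2^*=\frac{2n}{n-2}$, $a_n=\frac{4(n-1)}{n-2}$, and
$$ E_\gamma(f)=\int_M\big(a_n|df|^2+\Scal_\gamma f^2\big)\,dv_\gamma . $$
Let $\omega_n$ be the volume of the unit $n$-sphere, and $\Lambda_n=n(n-1)\omega_n^{2/n}$ its Yamabe constant.

\begin{theo}\label{th:split}
Given $n\geq3$ and $\sigma>0$, there exist $L,\delta>0$ with the following property. Suppose that $M$ has a separating $(L,\delta)$-neck, and that
\begin{equation}\label{eq:positive}
 E_\gamma(f)\geq\sigma\Lambda_n\|f\|_{2^*}^2
 \quad\text{for all $f$ supported in }M_-\cup C_L .
\end{equation}
Then every filling of $(M,[\gamma])$ is a boundary connected sum $\bar X=\bar X_-\natural\,\bar X_+$ of compact manifolds with $\partial\bar X_\pm=\hat M_\pm$.
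\end{theo}

There is no hypothesis on $M_+$. The theorem is the counterpart, for a connected boundary with a neck, of the connectedness theorem of Witten--Yau and Cai--Galloway \cite{WY,CG}. As there, positivity on one side cannot simply be omitted: see Remark~\ref{rem:sharp}.

The two pieces carry conformally compact metrics that are almost Einstein (Remark~\ref{rem:cap}). We do not prove that they carry Einstein metrics, and one should probably allow singularities:

\begin{ques}
Suppose that arbitrarily thin connected sums of two conformal manifolds of positive Yamabe type have fillings. Does each of the two have a filling, possibly singular in codimension four?
\end{ques}

\medskip
Both theorems give obstructions to the Dirichlet problem. Those of Gursky--Han and Gursky--Han--Stolz \cite{GH,GHS} come from the Dirac operator, and concern a given spin filling in high dimension. Theorem~\ref{th:handle} already applies to four-dimensional fillings. For instance, let $\bar X=(\setR P^3-B^3)\times[0,1]$. The sphere $\partial B^3\times\{\frac12\}$ is not null-homotopic in $\bar X$, so no conformal class with a long, almost round neck along it is filled by $X$. Theorem~\ref{th:split} can exclude all topological types at once:

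\begin{coro}\label{co:none}
Let $M_1$ and $M_2$ be closed connected manifolds of dimension $n\geq4$. Suppose that $M_1$ has a metric of positive scalar curvature and is not the boundary of a compact manifold. Then $M_1\#M_2$ carries a nonempty $C^2$-open set of conformal classes that have no filling. If $M_2$ also has a metric of positive scalar curvature, these classes can be chosen of positive Yamabe type.
\end{coro}

One can take $M_1=\setC P^2$, whose Euler characteristic is odd. Thus $\setC P^2\#\overline{\setC P}{}^2$, which is simply connected and bounds a $D^3$-bundle over $S^2$, has positive conformal classes with no filling. In dimension five one can take $M_1=M_2=\mathrm{SU}(3)/\mathrm{SO}(3)$. Every closed three-manifold bounds, so the argument leaves open the following:

\begin{ques}
Is there an orientable conformal three-manifold with no filling?
\end{ques}

\medskip
The paper is organized as follows. We describe the geodesics near infinity in \S\,\ref{sec:geod}, and use them to define the measures $\mu_p$ in \S\,\ref{sec:measure}. The differential inequality for their densities is proved in \S\,\ref{sec:scal}. Up to that point no neck is involved. The alternative for $\mu_p$ is established in \S\,\ref{sec:conc}, and turned into a comparison of distances in \S\,\ref{sec:compare}. The handle is built in \S\,\ref{sec:handle}, and shown to separate in \S\,\ref{sec:sep}. The corollary is deduced in \S\,\ref{sec:none}.

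\section{Geodesics near infinity}\label{sec:geod}

Let $(X,g)$ be Poincar\'e--Einstein, and let $\gamma$ be a smooth metric in its conformal infinity. By the regularity theorem of \cite{CDLS} and the expansion of \cite{FG}, the end of $X$ is identified with $[r_0,\infty)\times M$ in such a way that
\begin{equation}\label{eq:normal}
 g=dr^2+e^{2r}\gamma_r,\qquad \gamma_r=\gamma-e^{-2r}P_\gamma+o(e^{-2r}).
\end{equation}
Here $P_\gamma$ is the Schouten tensor, and the expansion can be differentiated any number of times. If $\gamma$ is replaced by $e^{-2\omega}\gamma$, then $r$ is replaced by a function $r'$ such that $r'-r$ extends continuously to $M$ with value $\omega$. We give $\bar X$ the smooth structure in which $e^{-r}$ is a defining function in this collar; this does not change its diffeomorphism type. We extend $r$ by the constant $r_0$ on the rest of $X$, so that $r$ is $1$-Lipschitz.

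With $\Delta=\operatorname{tr}\nabla^2$, formula \eqref{eq:normal} gives
\begin{gather}
 \nabla^2r=\big(1+O(e^{-2r})\big)(g-dr^2),\label{eq:hess}\\
 \Delta r=n+\frac{\Scal_\gamma}{2(n-1)}e^{-2r}+o(e^{-2r}).\label{eq:lap}
\end{gather}
Take $r_0$ so large that $\nabla^2r\geq\frac12(g-dr^2)$ and $\frac14\gamma\leq\gamma_r\leq4\gamma$ in the collar. \emph{In this section the constants may depend on $(X,g)$ and $\gamma$.}

\begin{lemm}\label{le:geod}
Let $\xi(s)$, $s\geq0$, be a unit speed geodesic that starts in the collar at level $r_*$, with $\dot r(0)\geq0$. Put $v=(1-\dot r^2)^{1/2}$. Then $r$ increases to $\infty$ along $\xi$, one has $v\leq Ce^{r_*-r}$, and the projection of $\xi$ to $M$ has length at most $2\pi e^{-r_*}$.
\end{lemm}

\begin{proof}
We may suppose $v>0$. From $\ddot r\geq\frac12(1-\dot r^2)$ we get $\dot r\geq\tanh\frac s2$, hence $\int_0^\infty v\,ds\leq\pi$. The projection has speed at most $2e^{-r}v$, which bounds its length. By \eqref{eq:hess}, the derivative of $\log v$ is $-(1+O(e^{-2r}))\dot r$, and integration gives the bound on $v$.
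\end{proof}

A \emph{ray} is a unit speed geodesic $[0,\infty)\to X$ that minimizes between any two of its points. By the lemma, a ray has an endpoint in $M$. Moreover, if rays from $p$, or minimizing segments from $p$ with lengths tending to infinity, converge to a ray, then their endpoints converge in $\bar X$ to its endpoint. In particular every point of $M$ is the endpoint of a ray from $p$.

\begin{lemm}\label{le:busemann}
For $p\in X$, the function $d(p,\cdot)-r$ extends continuously to $\bar X$. Its boundary value $w_p$ is Lipschitz, and
\begin{enumerate}
\item $|w_p-w_q|\leq d(p,q)$;
\item for each $\alpha>0$ there is $C$ such that $w_p(y')\geq r(p)-C$ whenever $p$ lies in the collar above a point $y$ with $d_\gamma(y,y')\geq\alpha$.
\end{enumerate}
\end{lemm}

\begin{proof}
On each line $[r_0,\infty)\times\{y\}$, the function $d(p,\cdot)-r$ is nonincreasing and at least $-r(p)$. So it has a limit $w_p(y)$, and (1) is clear. Consider a minimizing segment from $p$ to $(r,y)$, with $r>r(p)$, and apply Lemma~\ref{le:geod} from the last time it is at level $r(p)$. The part of its final velocity tangent to the level set has norm at most $Ce^{r(p)-r}$. By the first variation formula, the functions $y\mapsto d(p,(r,y))-r$ are Lipschitz for $\gamma$, uniformly in $r$. Thus they converge uniformly, and $w_p$ is Lipschitz.

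For (2), let $r_*$ be the minimum of $r$ on a ray from $p$ to $y'$. If $r_*>r_0$, apply Lemma~\ref{le:geod} on each side of a lowest point, to get $\alpha\leq4\pi e^{-r_*}$. In every case $r_*$ is bounded in terms of $\alpha$. The ray goes down from $r(p)$ to $r_*$ and then up, so $w_p(y')\geq r(p)-2r_*$.
\end{proof}

\section{The visual measure}\label{sec:measure}

We define
\begin{equation}\label{eq:mu}
 \mu_p=\frac{2^n}{\omega_n}\,e^{-nw_p}\,dv_\gamma .
\end{equation}
Replacing $\gamma$ by $e^{-2\omega}\gamma$ replaces $w_p$ by $w_p-\omega$, so this measure does not depend on $\gamma$. By Lemma~\ref{le:busemann},
\begin{equation}\label{eq:harnack}
 e^{-nd(p,q)}\mu_p\leq\mu_q\leq e^{nd(p,q)}\mu_p ,
\end{equation}
and $\mu_p(K)\to0$ when $p$ tends to a point of $M$ outside the compact set $K$. Let $V(s)$ be the volume of a ball of radius $s$ in $\setH$.

\begin{lemm}\label{le:volume}
\begin{enumerate}
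\item One has $\mu_p(M)\leq1$, and $\vol B(p,s)\geq\mu_p(M)V(s)$ for all $s$.
\item Let $\mathcal U$ be a closed set of unit vectors at $p$, of normalized measure $\alpha$. Let $Z\subset M$ be the set of endpoints of the rays with initial vector in $\mathcal U$. Then $\mu_p(Z)\geq\mu_p(M)-1+\alpha$.
\end{enumerate}
\end{lemm}

\begin{proof}
The volume form of $g$ is $(1+o(1))e^{nr}dr\,dv_\gamma$, and $V(s)\sim\omega_ne^{ns}/(2^nn)$. Since $d(p,(r,y))-r\to w_p(y)$ uniformly, for compact $K\subset M$ and any $r_1\geq r_0$ we have
\begin{equation}\label{eq:ratio}
 \mu_p(K)=\lim_{s\to\infty}\frac{\vol\big(B(p,s)\cap([r_1,\infty)\times K)\big)}{V(s)} .
\end{equation}
With $K=M$, the Bishop--Gromov inequality gives (1).

The set $Z$ is closed. Let $K\subset M-Z$ be compact. For $r_1$ large, every minimizing segment from $p$ to $[r_1,\infty)\times K$ has its initial vector outside $\mathcal U$, since otherwise a limit of such segments would be a ray ending in $K\cap Z$. Bishop's bound on the Jacobian of $\exp_p$ and \eqref{eq:ratio} then give $\mu_p(K)\leq1-\alpha$. This proves (2).
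\end{proof}

For a point $a\in\setH$, we write $\nu_a$ for the measure \eqref{eq:mu}. It is the usual visual probability measure on $S^n$, and the $\nu_a$ are exactly the normalized volume forms of the round metrics in the standard conformal class. In the coordinates \eqref{eq:model}, the function $r$ associated with $\gamma_0$ is $\rho-\log2$.

We shall use the following elementary facts. The function $t$ is $1$-Lipschitz on $\setH$, and the sets $\{t\geq s\}$ and $\{t\leq s\}$ are half-spaces. The rays from $a$ that meet a convex set at distance $D$ have their directions in a cap of angular radius $\arcsin(1/\cosh D)$. In particular,
\begin{equation}\label{eq:slab}
 |t(a)|\leq s-5\quad\Longrightarrow\quad\nu_a(C_s)\geq\tfrac45 .
\end{equation}

\section{Scalar curvature at infinity}\label{sec:scal}

The aim of this section is to show that the metric $4e^{-2w_p}\gamma$ has scalar curvature at most $n(n-1)$. This is the observation behind \cite{DJ,LQS}. The metric is only Lipschitz, and we give a proof of the weak form that we need.

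\begin{prop}\label{pr:sub}
Write $\mu_p=\psi^{2^*}dv_\gamma$. For every Lipschitz function $f\geq0$,
\begin{equation}\label{eq:sub}
 \int_M\big(a_n\langle d\psi,df\rangle+\Scal_\gamma\psi f\big)\,dv_\gamma
 \leq\Lambda_n\int_M\psi^{2^*-1}f\,dv_\gamma .
\end{equation}
\end{prop}

\begin{proof}
Let $\omega$ be a smooth function on $M$ with $\omega\leq w_p$ near a point $y$, and $\omega(y)=w_p(y)$. Let $r'$ be the function associated with $\gamma'=e^{-2\omega}\gamma$. Then $u=d(p,\cdot)-r'$ has boundary value $w_p-\omega$. It is nonincreasing along the gradient lines of $r'$, so $u\geq0$ in a neighbourhood of $y$ in $\bar X$.

Let $\xi$ be a ray from $p$ to $y$. Along $\xi$ the function $u$ is nondecreasing, with limit $0$. Hence, for $s$ large, $u(\xi(s))=0$ and $\xi(s)$ is a local minimum of $u$. The distance from $p$ is smooth at $\xi(s)$, so the Laplacian comparison theorem gives, at that point,
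$$ \Delta r'\leq\Delta d(p,\cdot)\leq n\coth s=n+2ne^{-2s}+O(e^{-4s}). $$
Since $r'(\xi(s))=s$, formula \eqref{eq:lap} for $\gamma'$ yields $\Scal_{\gamma'}(y)\leq4n(n-1)$. In other words, $4e^{-2\omega}\gamma$ has scalar curvature at most $n(n-1)$ at $y$.

Now $\psi=\omega_n^{-1/2^*}(2e^{-w_p})^{(n-2)/2}$. By the conformal transformation law, we have shown that
$$ -a_n\Delta\psi+\Scal_\gamma\psi\leq\Lambda_n\psi^{2^*-1} $$
in the viscosity sense. Regard the right-hand side as a given continuous function. For a linear elliptic equation with smooth coefficients and continuous right-hand side, a continuous viscosity subsolution is a subsolution in the sense of distributions \cite{Ish}. As $\psi$ is Lipschitz, \eqref{eq:sub} follows.
\end{proof}

\begin{coro}\label{co:local}
For every Lipschitz function $\eta$ with values in $[0,1]$,
\begin{equation}\label{eq:local}
 E_\gamma(\eta\psi)\leq\Lambda_n\|\eta\psi\|_{2^*}^2\;\mu_p(\supp\eta)^{2/n}+a_n\|d\eta\|_n^2 .
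\end{equation}
\end{coro}

\begin{proof}
With $f=\eta^2\psi$, inequality \eqref{eq:sub} reads
$$ E_\gamma(\eta\psi)\leq\Lambda_n\int(\eta\psi)^2\psi^{2^*-2}+a_n\int|d\eta|^2\psi^2 . $$
Apply H\"older's inequality to both terms, and use $\|\psi\|_{2^*}\leq1$.
\end{proof}

Observe that \eqref{eq:local} contains no constant depending on the filling, and involves $\gamma$ only on the support of $\eta$.

\section{Concentration in the neck}\label{sec:conc}

Both theorems are proved by contradiction. \emph{From here to the end of \S\,\ref{sec:sep}, we fix a sequence of Poincar\'e--Einstein manifolds $(X_j,g_j)$ with $(L_j,\delta_j)$-necks, where $L_j\to\infty$ and $\delta_j\to0$.} It is enough to show that the conclusions hold for $j$ large. We often omit the index $j$, and $o(1)$ now refers to $j\to\infty$. All the statements below apply to subsequences. To prove that an estimate is uniform in a point of $X_j$, it therefore suffices to test it on sequences of points.

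The neck $C_L$ is a subset both of $M$ and of $S^n$. For measures $\mu$ on $M$ and $\nu$ on $S^n$, put
$$ \|\mu-\nu\|=|\mu-\nu|(C_L)+\mu(M-C_L)+\nu(S^n-C_L). $$

\begin{defi}
A sequence $p_j\in X_j$ \emph{sees the neck} if $\liminf\mu_{p_j}(C_s)>0$ for some fixed $s$. A sequence $a_j\in\setH$ is a \emph{centre} of $(p_j)$ if $\|\mu_{p_j}-\nu_{a_j}\|\to0$.
\end{defi}

By \eqref{eq:harnack}, if $(p_j)$ sees the neck, so does any sequence at bounded distance from it.

\begin{prop}\label{pr:centre}
A sequence that sees the neck has a centre. In particular $\mu_{p_j}(M)\to1$.
\end{prop}

\begin{proof}
The cylinder has constant positive scalar curvature and is conformal to an open subset of $S^n$. So, for $f$ supported in $C_L$,
\begin{equation}\label{eq:sobolev}
 E_\gamma(f)=(1+o(1))E_{\gamma_0}(f)\geq(1-o(1))\Lambda_n\|f\|_{2^*}^2 .
\end{equation}
Let $\eta_1(t)$ be equal to $1$ on $C_{L/4}$, supported in $C_{L/2}$, and of slope $O(1/L)$. Then $\|d\eta_1\|_n^n=O(L^{1-n})\to0$. By hypothesis, $\|\eta_1\psi\|_{2^*}$ is bounded away from zero. Comparing \eqref{eq:local} with \eqref{eq:sobolev}, we obtain $\mu_p(C_{L/2})\geq1-o(1)$.

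Next let $\eta_2(t)$ be equal to $1$ on $C_{L/2}$, supported in $C_L$, and of slope $O(1/L)$. Put $f=\eta_2\psi$. Since the total mass is at most $1$, we have $\|f\|_{2^*}\to1$, and $f^{2^*}dv_{\gamma_0}$ differs from $\mu_p$ by $o(1)$ in total variation. By \eqref{eq:local} and \eqref{eq:sobolev}, $E_{\gamma_0}(f)\to\Lambda_n$.

Transferred conformally to $S^n$, the functions $f\geq0$ thus form a normalized minimizing sequence for the sharp Sobolev inequality. The $L^{2^*}$ distance from such a sequence to the set of positive normalized extremals tends to zero \cite{Lio,BE}. The $2^*$-th powers of these extremals are the densities of the measures $\nu_a$, which proves the proposition.
\end{proof}

\section{Comparison with hyperbolic space}\label{sec:compare}

We now show that passing from a point to its centre almost preserves distances.

\begin{prop}\label{pr:iso}
Suppose that $(p_j)$ sees the neck. Then:
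\begin{enumerate}
\item $(X_j,g_j,p_j)$ converges to $\setH$ in the pointed $C^\infty$ topology;
\item if $d(p_j,q_j)$ is bounded, and $(a_j)$, $(b_j)$ are centres of $(p_j)$, $(q_j)$, then
$$ d(a_j,b_j)-d(p_j,q_j)\longrightarrow0 . $$
\end{enumerate}
\end{prop}

\begin{proof}
For fixed $R$, Proposition~\ref{pr:centre} gives $\mu_q(M)\to1$ uniformly for $q\in B(p_j,R)$. By Lemma~\ref{le:volume}, $\vol B(q,s)\geq(1-o(1))V(s)$ for these $q$ and all $s$. Under a two-sided Ricci bound, almost Euclidean volume of small balls gives a lower bound on the harmonic radius \cite[\S\,3]{And}. By the Einstein equation, every subsequence then has a further subsequence converging smoothly to a complete manifold with $\Ric=-ng$, whose balls have volume $V(s)$. By the equality case of Bishop's inequality, the limit is $\setH$. This proves (1).

Write $d=d(p,q)$ and $D=d(a,b)$, and fix $\epsilon>0$. At $b$, consider the directions making an angle $\vartheta$ with the direction pointing away from $a$. At the corresponding points of $S^n$, for $\vartheta\leq\pi/2$,
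$$ \frac{d\nu_b}{d\nu_a}=(\cosh D+\sinh D\cos\vartheta)^n\geq(e^D\cos\vartheta)^n . $$
The cap $Z=\{\cos\vartheta\geq e^{-\epsilon}\}$ has $\nu_b$-measure $\alpha>0$ depending only on $\epsilon$. From $\mu_q\leq e^{nd}\mu_p$ we get
$$ \alpha\leq e^{nd}\nu_a(Z)+o(1)\leq e^{n(d+\epsilon-D)}\alpha+o(1). $$
Hence $D\leq d+\epsilon+o(1)$.

For the opposite inequality, (1) provides a closed cap $\mathcal U$ of unit vectors at $p$, of measure $\alpha'>0$ independent of $j$, such that $\exp_p(d\,v)$ is within $\epsilon$ of $q$ for all $v\in\mathcal U$. Let $Z'$ be the set of endpoints of the rays with initial vector in $\mathcal U$. If $\xi$ is such a ray and $y$ its endpoint, then $w_{\xi(d)}(y)=w_p(y)-d$. Thus $w_q\leq w_p-d+\epsilon$ on $Z'$, that is, $\mu_q\geq e^{n(d-\epsilon)}\mu_p$ on $Z'$. By Lemma~\ref{le:volume}, $\mu_p(Z')\geq\alpha'-o(1)$. With $Z''=Z'\cap C_L$, we deduce $\nu_a(Z'')\geq\alpha'-o(1)$ and
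$$ e^{nD}\nu_a(Z'')\geq\nu_b(Z'')\geq e^{n(d-\epsilon)}\nu_a(Z'')-o(1). $$
Hence $D\geq d-\epsilon-o(1)$.
\end{proof}

Near the boundary the centres are explicit. Above the neck, define
$$ \kappa:[r_0,\infty)\times C_L\longrightarrow\setH,\qquad \kappa(r,y)=(\rho=r+\log2,\ y), $$
using the coordinates \eqref{eq:model}. We may suppose $r_0>0$.

\begin{lemm}\label{le:collar}
Fix $T'>0$. There are numbers $r_j$ such that, uniformly on $[r_j,\infty)\times C_{T'}\subset X_j$, the tensor $\kappa^*g_\setH-g$ tends to zero with all its covariant derivatives, and $\|\mu_p-\nu_{\kappa(p)}\|\to0$.
\end{lemm}

\begin{proof}
Both metrics have the form \eqref{eq:normal}. Their difference is $e^{2r}(\gamma_0-\gamma)$ plus a term of norm $O(e^{-2r})$, and each derivative along $M$ gains a factor $e^{-r}$. So the first assertion holds on a region $\mathcal R=[r_j',\infty)\times C_{T'+1}$, if $r'_j\geq1$ is large enough.

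Let $a=\kappa(p)$, and let $\xi$ be a ray from $a$ contained in $\kappa(\mathcal R)$, with endpoint $y$. Put $v^2=1-\dot\rho^2$. By \eqref{eq:model}, $\ddot\rho\geq v^2\tanh\rho\geq v^2/2$, so $\int v^2\,ds\leq4$. The two metrics have the same radial part, hence the curve $\kappa^{-1}\xi$ has $g$-speed at most $1+o(1)v^2$. It follows that $w_p(y)\leq w_a(y)+o(1)$. Therefore $\mu_p\geq(1-o(1))\nu_a$ on the set of such endpoints $y$.

The complement of $\kappa(\mathcal R)$ is the union of a tube around the axis and two half-spaces. These three convex sets are far from $a$ when $|t(a)|\leq T'$ and $\rho(a)$ is large. So, for $r_j$ large enough, the set of such endpoints has $\nu_a$-measure at least $1-1/j$. As $\mu_p(M)\leq1$, the second assertion follows.
\end{proof}

\section{Construction of the handle}\label{sec:handle}

In this section we prove Theorem~\ref{th:handle}. Fix $T$, and consider the open set
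$$ U=\{p\in X:\ \mu_p(C_{T+10})>\tfrac12\}. $$
Take $r_j$ as in Lemma~\ref{le:collar}, with $T'=T+12$. By Lemma~\ref{le:busemann}(2), after increasing $r_j$ we may suppose that
\begin{equation}\label{eq:above}
 U\cap\{r\geq r_j\}\subset[r_j,\infty)\times C_{T+11},
\end{equation}
and that the unit balls centred in $U\cap\{r\geq r_j+1\}$ lie in $[r_j,\infty)\times C_{T+12}$.

\begin{lemm}\label{le:beta}
For $j$ large there is a smooth map $\beta:U\to\setH$, equal to $\kappa$ where $r\geq r_j+2$, such that uniformly on $U$:
\begin{enumerate}
\item $\|\mu_p-\nu_{\beta(p)}\|\to0$;
\item $\beta^*g_\setH-g$ tends to zero with all its covariant derivatives.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $U'$ be the set of points at distance less than $2$ from $U$. Every sequence in $U'$ sees the neck. By Proposition~\ref{pr:centre}, we can choose $\beta_0:U'\to\setH$ with $\|\mu_p-\nu_{\beta_0(p)}\|\to0$ uniformly. Since $\mu_p$ is continuous in $p$, we can take $\beta_0$ constant on the pieces of a countable Borel partition.

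We smooth $\beta_0$ by averaging, in the manner of \cite{Kar}. Regard $\setH$ as the hyperboloid in Minkowski space, and let $\Pi$ be the radial projection of the future cone onto it. Fix a smooth function $\phi\geq0$ on $[0,\infty)$, equal to $1$ near $0$ and supported in $[0,1)$. For $p\in U$ put
$$ \beta_1(p)=\Pi\Big(\int_X\phi\big(d(p,q)\big)\,\beta_0(q)\,dv_g(q)\Big),\qquad
 \beta=\Pi\big(\chi\beta_1+(1-\chi)\kappa\big). $$
Here $\chi=\chi(r-r_j)$ is a fixed cutoff, equal to $1$ for $r\leq r_j+1$ and to $0$ for $r\geq r_j+2$. The second formula makes sense by \eqref{eq:above}. By Proposition~\ref{pr:iso}, for $j$ large the injectivity radius exceeds $2$ on $U$, and $\beta_0$ is bounded on unit balls centred in $U$. So $\beta$ is smooth. The construction commutes with the isometries of $\setH$.

Let $p_j\in U$ be any sequence. Use Proposition~\ref{pr:iso}(1) to identify a fixed large ball of $\setH$, centred at $o$, with a neighbourhood of $p_j$, so that $g_j\to g_\setH$ smoothly. Compose all maps to $\setH$ with an isometry sending $\beta_0(p_j)$ to $o$. By Proposition~\ref{pr:iso}(2), the map $\beta_0$ distorts distances on $B(o,\frac32)$ by $o(1)$. A subsequence therefore converges uniformly to a distance preserving map, which is the restriction of an isometry $A$ of $\setH$.

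The kernels $\phi(d(p,q))$ converge smoothly. By rotational symmetry, the average of $A$ around $p$ against the limit kernel is a positive multiple of $A(p)$. Hence $\beta_1\to A$ smoothly on $B(o,\frac14)$.

If $r(p_j)\geq r_j+1$, then Lemma~\ref{le:collar} and Proposition~\ref{pr:iso}(2), the latter with $q_j=p_j$, show that $\kappa$ also converges uniformly to $A$ on this ball. The convergence is smooth, because the metrics $\kappa^*g_\setH$ converge smoothly. The derivatives of $\chi$ are bounded, as are those of $r$ for $r\geq r_j$. Thus in all cases $\beta$ and all its derivatives at $p_j$ converge to those of $A$. This gives (2), and also $d(\beta(p_j),\beta_0(p_j))\to0$, which gives (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:handle}]
Let $\Sigma=\{|t|<T+2\}\subset\setH$ and $W=\beta^{-1}(\Sigma)$. We show that, for $j$ large, $\beta:W\to\Sigma$ is a diffeomorphism.

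By Lemma~\ref{le:beta}(2), it is a local diffeomorphism that changes lengths by a factor at most $2$. By Lemma~\ref{le:beta}(1) and \eqref{eq:slab}, we have $\mu_p(C_{T+10})\geq\frac34$ on $W$, so the closure of $W$ in $X$ lies in $U$. A partial lift of a $C^1$ path in $\Sigma$ has finite length. It therefore has a limit in the complete manifold $X$, this limit lies in $U$, and the lift can be continued. So $\beta:W\to\Sigma$ has the path lifting property, and it is a covering provided $W$ is not empty.

If $a\in\Sigma$ and $\rho(a)\geq r_j+2+\log2$, then $\kappa^{-1}(a)\in U$ by Lemma~\ref{le:collar} and \eqref{eq:slab}. Hence $\kappa^{-1}(a)$ is a preimage of $a$. Now fix $j$, and let $a$ tend to a point of the sphere $S$ at infinity. The measure $\nu_a$ concentrates at that point, whereas the measures $\mu_p$ with $r(p)\leq r_j+2$ have uniformly bounded densities. By Lemma~\ref{le:beta}(1), every preimage $p$ of $a$ eventually satisfies $r(p)>r_j+2$, and is then equal to $\kappa^{-1}(a)$. The covering thus has one sheet.

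Let $\Psi$ be the restriction of $\beta^{-1}$ to $H_T$. It coincides with $\kappa^{-1}$ for $\rho$ large. So it extends to an embedding of $\bar H_T$, which is the identity on $C_T$. The estimate on $\Psi^*g-g_\setH$ is Lemma~\ref{le:beta}(2).
\end{proof}

\begin{rema}\label{rem:cap}
Take $T=2$ and $k=2$, and remove from $X$ the part $|t|<1$ of the handle. On each of the two remaining parts $1\leq|t|\leq2$, interpolate between $\Psi^*g$ and $g_\setH$ by a cutoff function of $t$. A hyperbolic half-space can then be attached along each of the two faces $t=\pm1$. This produces a conformally compact metric with $|\Ric+ng|=O(\epsilon)$, which is Einstein outside the two interpolation regions. In this sense every filling is, up to a small error, a Maskit combination.
\end{rema}

\section{Separation}\label{sec:sep}

We now suppose in addition that the boundaries are connected, that the necks separate, and that \eqref{eq:positive} holds with a fixed $\sigma>0$. Consider the continuous function
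$$ m(p)=\mu_p(M_-) $$
on $X$, and fix $c\in(0,\frac14)$ with $\sigma c^{1-2/n}\geq4c$. The point is that $m$ can cross the value $c$ only inside the handle.

\begin{lemm}\label{le:cross}
A sequence $p_j\in X_j$ with $m(p_j)=c$ sees the neck.
\end{lemm}

\begin{proof}
Let $\eta$ be equal to $1$ on $M_-$, to $1-t/\ell$ for $0\leq t\leq\ell$, and to $0$ elsewhere. Fix $\ell$, depending only on $n$ and $c$, so large that $a_n\|d\eta\|_n^2\leq c\Lambda_n$ for all large $j$. We have $c\leq\|\eta\psi\|_{2^*}^{2^*}\leq\mu_p(\supp\eta)$. By \eqref{eq:positive} and \eqref{eq:local},
$$ 4c\leq\sigma c^{1-2/n}\leq\Lambda_n^{-1}E_\gamma(\eta\psi)\leq\mu_p(\supp\eta)+c . $$
Since $\supp\eta\subset M_-\cup C_\ell$, it follows that $\mu_p(C_\ell)\geq2c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:split}]
Choose $T$ so large that $\nu_a(\{t\leq0\})$ is at most $c/2$ when $t(a)\geq T-1$, and at least $1-c/2$ when $t(a)\leq1-T$. Construct $\beta$ and $\Psi$ as in \S\,\ref{sec:handle}, for this value of $T$.

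Let $m(p_j)=c$. By Lemma~\ref{le:cross} and Proposition~\ref{pr:centre}, the sequence has a centre $(a_j)$, and $\nu_{a_j}(\{t\leq0\})\to c$. Hence $|t(a_j)|<T-1$ for $j$ large, and $p_j\in U$ by \eqref{eq:slab}. The sequence $\beta(p_j)$ is another centre, so $d(\beta(p_j),a_j)\to0$ by Proposition~\ref{pr:iso}(2). Thus $|t(\beta(p_j))|<T$. We have shown that, for $j$ large, $m$ does not take the value $c$ on
$$ X'=X-\Psi(\{|t|<T\}). $$

By Lemma~\ref{le:beta}(1), we have $m<c$ on the face $\Psi(\{t=T\})$ and $m>c$ on the face $\Psi(\{t=-T\})$. So no path in $X'$ joins the two faces, and the ball $D=\Psi(\bar H_T\cap\{t=0\})$ separates $\bar X$ into two pieces $\bar X_\pm$. The manifolds $M_\pm$ are connected and meet $D$ from opposite sides. Therefore $\partial\bar X_\pm=M_\pm\cup_SD$, which is $\hat M_\pm$ after rounding the corner.
\end{proof}

\begin{rema}\label{rem:sharp}
Let $N$ be a closed hyperbolic $n$-manifold. The metric $ds^2+\cosh^2\!s\;g_N$ on $\setR\times N$ is hyperbolic and has two ends. Remove a small half-space in each end, and identify the two boundaries by an isometry. This gives a hyperbolic filling $X$ of a connected sum of two copies of $N$, with a round neck as long as we wish. The ball along which we glued does not separate. As $X$ is aspherical, any other ball spanning $S$ is homotopic to it relative to $S$, and does not separate either. So the handle need not separate without \eqref{eq:positive}.
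\end{rema}

\section{Conformal classes without filling}\label{sec:none}

It remains to produce necks satisfying \eqref{eq:positive}.

\begin{proof}[Proof of Corollary~\ref{co:none}]
Start from a metric of positive scalar curvature on $M_1$. In normal coordinates at a point, replace it by the Euclidean metric on a ball of radius $\lambda$, with a cutoff on the ball of radius $2\lambda$. The metric changes by $O(\lambda^2)$, and the scalar curvature changes by $O(1)$ on a set of volume $O(\lambda^n)$. For $\lambda$ small, the Yamabe constant therefore remains positive. After scaling, we have a metric $\gamma_1$ that is flat on a unit ball, with Yamabe constant $2\sigma\Lambda_n>0$. Choose also a metric $\gamma_2$ on $M_2$ that is flat on a unit ball.

Let $L$ and $\delta$ be given by Theorem~\ref{th:split} for this $\sigma$, and let $L'\geq L$. Remove the balls of radius $e^{-2L'}$, and identify the two annuli $\{e^{-2L'}\leq|x|\leq1\}$ by an inversion. We obtain a conformal class $[\gamma]$ on $M=M_1\#M_2$ with an $(L',0)$-neck, such that $M_-\cup C_{L'}$ is conformal to a subset of $(M_1,\gamma_1)$. So \eqref{eq:positive} holds for $\gamma$, with $2\sigma$ in place of $\sigma$.

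Every metric close enough to $\gamma$ in $C^2$ has an $(L,\delta)$-neck and satisfies \eqref{eq:positive}. If its conformal class had a filling, then $M_1=\hat M_-$ would bound the compact manifold $\bar X_-$, contrary to the hypothesis.

Finally, suppose that $M_2$ has a metric of positive scalar curvature. We can then choose $\gamma_2$ with positive Yamabe constant as well. Let $\Lambda>0$ be the smaller of the two Yamabe constants. Following \cite{Kob}, take functions with $\eta_1^2+\eta_2^2=1$, supported in $M_-\cup C_{L'}$ and $M_+\cup C_{L'}$ respectively, and of slope $O(1/L')$. Then
\begin{align*}
 E_\gamma(f)&=E_\gamma(\eta_1f)+E_\gamma(\eta_2f)-a_n\int\big(|d\eta_1|^2+|d\eta_2|^2\big)f^2\\
 &\geq\big(\Lambda-a_n\|d\eta_1\|_n^2-a_n\|d\eta_2\|_n^2\big)\|f\|_{2^*}^2 .
\end{align*}
The constant is positive for $L'$ large, and positivity of the Yamabe constant is an open condition.
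\end{proof}

\begin{thebibliography}{CDLS}

\bibitem[And]{And} M. T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990), 429--445.

\bibitem[BCG]{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem[BE]{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991), 18--24.

\bibitem[Biq]{Biq} O. Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque 265 (2000).

\bibitem[CG]{CG} M. Cai and G. J. Galloway, \emph{Boundaries of zero scalar curvature in the AdS/CFT correspondence}, Adv. Theor. Math. Phys. 3 (1999), 1769--1783.

\bibitem[CYZ]{CYZ} S.-Y. A. Chang, P. Yang and R. Zhang, \emph{On the Poincar\'e--Einstein manifolds with cylindrical conformal infinity}, preprint (2025).

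\bibitem[CDLS]{CDLS} P. T. Chru\'sciel, E. Delay, J. M. Lee and D. N. Skinner, \emph{Boundary regularity of conformally compact Einstein metrics}, J. Differential Geom. 69 (2005), 111--136.

\bibitem[DJ]{DJ} S. Dutta and M. Javaheri, \emph{Rigidity of conformally compact manifolds with the round sphere as the conformal infinity}, Adv. Math. 224 (2010), 525--538.

\bibitem[FG]{FG} C. Fefferman and C. R. Graham, \emph{The ambient metric}, Ann. of Math. Studies 178, Princeton Univ. Press, 2012.

\bibitem[GL]{GL} C. R. Graham and J. M. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. 87 (1991), 186--225.

\bibitem[GH]{GH} M. J. Gursky and Q. Han, \emph{Non-existence of Poincar\'e--Einstein manifolds with prescribed conformal infinity}, Geom. Funct. Anal. 27 (2017), 863--879.

\bibitem[GHS]{GHS} M. J. Gursky, Q. Han and S. Stolz, \emph{An invariant related to the existence of conformally compact Einstein fillings}, Trans. Amer. Math. Soc. 374 (2021), 4185--4205.

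\bibitem[HP]{HP} S. W. Hawking and D. N. Page, \emph{Thermodynamics of black holes in anti-de Sitter space}, Comm. Math. Phys. 87 (1983), 577--588.

\bibitem[Ish]{Ish} H. Ishii, \emph{On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions}, Funkcial. Ekvac. 38 (1995), 101--120.

\bibitem[Kar]{Kar} H. Karcher, \emph{Riemannian center of mass and mollifier smoothing}, Comm. Pure Appl. Math. 30 (1977), 509--541.

\bibitem[Kob]{Kob} O. Kobayashi, \emph{Scalar curvature of a metric with unit volume}, Math. Ann. 279 (1987), 253--265.

\bibitem[Lee]{Lee} J. M. Lee, \emph{Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. 183 (2006), no. 864.

\bibitem[LQS]{LQS} G. Li, J. Qing and Y. Shi, \emph{Gap phenomena and curvature estimates for conformally compact Einstein manifolds}, Trans. Amer. Math. Soc. 369 (2017), 4385--4413.

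\bibitem[Lio]{Lio} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case, part 1}, Rev. Mat. Iberoamericana 1 (1985), 145--201.

\bibitem[MP]{MP} R. Mazzeo and F. Pacard, \emph{Maskit combinations of Poincar\'e--Einstein metrics}, Adv. Math. 204 (2006), 379--412.

\bibitem[WY]{WY} E. Witten and S.-T. Yau, \emph{Connectedness of the boundary in the AdS/CFT correspondence}, Adv. Theor. Math. Phys. 3 (1999), 1635--1655.

\end{thebibliography}

\end{document}
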